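\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Matrix-valued $l^2$-decoupling for the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$, we prove the sharp $l^2$-decoupling inequality for the moment curve in $\R^k$ for matrix-valued functions in Schatten norms, with a constant independent of the size of the matrices. The scalar case is the theorem of Bourgain, Demeter and Guth. We deduce a matrix-valued inequality that is uniform over polynomial curves of bounded degree.
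\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The sharp $l^2$-decoupling inequality for the moment curve was proved by Bourgain and Demeter \cite{BD} in the plane and by Bourgain, Demeter and Guth \cite{BDG} in all dimensions. It implies the main conjecture in Vinogradov's mean value theorem. Bilinear proofs, modelled on Wooley's efficient congruencing \cite{Woo}, were later given in \cite{Li,GLY,GLYZ}.

Fourier analysis on quantum tori and quantum Euclidean spaces requires inequalities for matrix-valued functions, with constants that do not depend on the size of the matrices. Such inequalities do not follow formally from scalar ones. For instance, a bounded Fourier multiplier on $L^p$ need not be completely bounded \cite{Pis,Har}. Matrix-valued forms of the planar Bochner--Riesz and restriction theorems were obtained by Lai \cite{Lai} and by Hong, Lai and Wang \cite{HLW}.

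In this paper we show that the theorem of \cite{BDG} holds for matrix-valued functions, in every degree $k$ and for the same exponents. To our knowledge this was not known for any $k\geq 3$. Our argument is closest to \cite{GLYZ}, from which we take the use of an asymmetric bilinear quantity together with decoupling in lower degree. It differs in two respects. One of the two factors is never separated into its pieces, and serves only as a matrix weight. Also, the induction is closed by differentiating the decoupling exponent in $p$, instead of by exchanging the two factors through H\"older's inequality.

\subsection{Motivation}
One special case does reduce to the scalar theorem. Consider an exponential sum $\sum_j a_je(x\cdot\xi_j)$ with matrix coefficients, and let $p$ be even. Its mean $p$-th power is a sum of terms $\tr(a_{j_1}a_{j_2}^*\cdots a_{j_p}^*)$, and each of these is at most $\prod_i\|a_{j_i}\|_{S^p}$. This reduction is unavailable for general functions, whose frequencies fill whole boxes.

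The known proofs for general functions estimate products such as $|F|^\alpha|G|^\beta$ and repeatedly change the exponents. For matrices, the size of such a product depends on how the factors are arranged, and different steps call for different arrangements. We use the single expression
\[
\int\tr\big(FV^{2/t}F^*\big)^{t/2},\qquad t=k(k-1),
\]
where $V$ is a local average of $G^*G$. As a function of $F$, it is the $t$-th power of a seminorm, so decoupling in degree $k-1$ applies to it. As a function of $V$, it is concave by a theorem of Epstein, so $V$ may be averaged further. Alternating these two operations gives our key estimate, Theorem \ref{weighted}.

\subsection{Frequency boxes}
Let $\gamma(s)=(s,s^2,\dots,s^k)$. For $c\in\R$ and $0\le j\le k$, let $\ell_{j,c}$ be the unique affine function on $\R^k$ with $\ell_{j,c}(\gamma(s))=(s-c)^j$. Explicitly,
\[
\ell_{j,c}(\xi)=\sum_{i=0}^j\binom ji(-c)^{j-i}\xi_i,\qquad \xi_0:=1.
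\]

\begin{defn}[Box over an interval]
For $I=[c,c+\sigma]$, put
\[
U_I=\{\xi\in\R^k:|\ell_{j,c}(\xi)|\le\sigma^j\text{ for }1\le j\le k\}.
\]
For $A\geq1$, put $I^A=[c,c+A\sigma]$.
\end{defn}

Thus $U_I$ is the usual parallelepiped around $\gamma(I)$, with sides comparable to $\sigma,\sigma^2,\dots,\sigma^k$ when $I\subseteq[0,1]$. We write $\cP_N$ for the partition of $[0,1]$ into $N$ equal intervals, and $\cP_N(J)$ for the set of its members contained in $J$.

\subsection{The main theorem}
Let $M_n$ be the space of complex $n\times n$ matrices. For $a\in M_n$, put $|a|=(a^*a)^{1/2}$ and $\|a\|_{S^p}=(\tr|a|^p)^{1/p}$. For $f:\R^k\to M_n$, put
\[
\|f\|_p=\Big(\int_{\R^k}\tr|f(x)|^p\,dx\Big)^{1/p},
\]
and let $\|f\|_\infty$ be the essential supremum of the operator norm of $f(x)$. For a compact set $U$, let $\cF(U)$ consist of the integrable $M_n$-valued functions with Fourier transform supported in $U$. Such functions are bounded and may be taken continuous.

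\begin{thm}[Matrix-valued decoupling]\label{main}
Let $k\ge1$, $2\le p<\infty$ and $\eps>0$. There is $C=C(k,p,\eps)$ such that for all $n,N\geq 1$ and all $f_I\in\cF(U_I)$, $I\in\cP_N$,
\[
\Big\|\sum_{I}f_I\Big\|_p\le CN^\eps\Big(1+N^{\frac12-\frac{k(k+1)}{2p}}\Big)\Big(\sum_I\|f_I\|_p^2\Big)^{1/2}.
\]
\end{thm}

\subsection{Polynomial curves}
Decoupling that is uniform over polynomials was proved for scalar functions in the plane by Yang \cite{Yang}. Theorem \ref{main} yields the following matrix-valued statement in $\R^k$.

\begin{thm}[Uniformity over polynomial curves]\label{poly}
Let $2\le p\le k(k+1)$, $d\geq k$ and $\eps>0$. There is $C=C(k,d,p,\eps)$ with the following property. Let $\Gamma:[0,1]\to\R^k$ be a polynomial curve of degree at most $d$ that lies in no affine hyperplane. Let $\cP$ be a partition of $[0,1]$ into closed intervals of length at least $\delta$. Then for all $n$ and all $f_I\in\cF(\conv\Gamma(I))$, $I\in\cP$,
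\[
\Big\|\sum_{I}f_I\Big\|_p\le C\delta^{-\eps}\Big(\sum_I\|f_I\|_p^2\Big)^{1/2}.
\]
\end{thm}

\noindent{\it Remark.}
\begin{enumerate}
\item The exponent in Theorem \ref{main} is sharp already for $n=1$; see \cite{BDG}.
\item Theorem \ref{main} extends to $f_I\in L^p(\R^k;S^p)$, where $S^p$ is the Schatten class on $l^2$. Compress to $n\times n$ corners and multiply by $h(\rho x)$, where $\hat h\in C_c^\infty$ and $h(0)=1$. Then apply Proposition \ref{enlarge} and let $\rho\to0$ and $n\to\infty$.
\item The scalar theorem is not used in the proof.
\end{enumerate}

\noindent{\it Outline of the paper.} Section \ref{secmain} derives Theorem \ref{main} from a bilinear inequality. Section \ref{secconst} collects basic properties of the decoupling constants. Section \ref{secweight} proves decoupling with a matrix weight, and Section \ref{secsplit} shows how to split a function according to its singular values. These two tools give the bilinear inequality in Section \ref{secbil}. Theorem \ref{poly} is proved in Section \ref{secpoly}. The appendix gives a consequence for finite matrices.

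\medskip
\noindent{\it Notation.}
\begin{enumerate}
\item We write $A\lesssim B$ for $A\le CB$. The constant may depend on $k$, on the Lebesgue exponents and on any subscripts, but never on $n$. Between Hermitian matrices, $\le$ and $\lesssim$ refer to the semidefinite order.
\item If $g=\sum_Ig_I$ is given with a decomposition, then $[g]_q=(\sum_I\|g_I\|_q^2)^{1/2}$.
\item We put $p_k=k(k+1)$ and $e(z)=e^{2\pi iz}$.
\end{enumerate}

\section{Proof of the main theorem}\label{secmain}

\begin{defn}[Decoupling constant]
Let $D_p(N)$ be the least constant such that $\|f\|_p\le D_p(N)[f]_p$ for all $n$ and all $f=\sum_{I\in\cP_N}f_I$ with $f_I\in\cF(U_I)$.
\end{defn}

\begin{prop}\label{exponent}
For $2\le p<\infty$, the limit
\[
\eta(p)=\lim_{N\to\infty}\frac{\log D_p(N)}{\log N}
\]
exists. The function $\Lambda(p)=p\,\eta(p)$ is convex and nonnegative on $[2,\infty)$, vanishes at $p=2$, and has all its slopes in $[0,\frac12]$.
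\end{prop}

The main step is the following improvement for separated pieces. We write $f_\tau=\sum_{I\subseteq\tau}f_I$.

\begin{thm}[Bilinear inequality]\label{bilinear}
Let $k\ge2$, and assume Theorem \ref{main} in degree $k-1$. Suppose that $\Lambda$ is differentiable at some $p>p_k$ and that
\begin{equation}\label{gap}
\Lambda(p)>(p-p_k)\Lambda'(p).
\end{equation}
Then there is $\kappa>0$ with the following property. Let $K\le M$ be powers of $2$, let $N=M^k$, and let $\tau,\tau'\in\cP_K$ be disjoint. If $f=\sum_{I\in\cP_N}f_I$ with $f_I\in\cF(U_I)$, then
\[
\|f_\tau f_{\tau'}^*\|_{p/2}\lesssim_K N^{2\eta(p)-\kappa}[f]_p^2.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
We must show that
\begin{equation}\label{goal}
\Lambda(p)\le\tfrac12\max(0,p-p_k).
\end{equation}
For $k=1$ this is contained in Proposition \ref{exponent}. Let $k\ge2$, and assume the theorem in degree $k-1$.

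Suppose that \eqref{gap} holds at a point $p>p_k$ of differentiability. Then $\eta=\eta(p)>0$. We use a standard bilinear reduction, as in \cite{GLYZ}. Let $K=2^{km}$ and $N=K^j$ with $j\ge k$, so that $N=M^k$ with $M\ge K$. We have
\[
\|f\|_p^2=\|ff^*\|_{p/2}\le\sum_{\tau,\tau'\in\cP_K}\|f_\tau f_{\tau'}^*\|_{p/2}.
\]
By H\"older's inequality and rescaling (Proposition \ref{enlarge}), the equal or adjacent pairs contribute at most
\[
3\sum_\tau\|f_\tau\|_p^2\le3D_p(N/K)^2[f]_p^2.
\]
Theorem \ref{bilinear} applies to all other pairs. Hence
\[
D_p(K^j)^2\le3D_p(K^{j-1})^2+C_KK^{j(2\eta-\kappa)}\qquad(j\ge k).
\]
Iteration gives $D_p(K^j)^2\lesssim_Kj\max(3,K^{2\eta-\kappa})^j$. Therefore $K^{2\eta}\le\max(3,K^{2\eta-\kappa})$, which is false for large $K$.

Thus $\Lambda(p)\le(p-p_k)\Lambda'(p)\le\frac12(p-p_k)$ at every point $p>p_k$ of differentiability. These points are dense, and $\Lambda$ is continuous on $(2,\infty)$. This proves \eqref{goal} for $p\ge p_k$. The remaining range follows because $\Lambda$ is nondecreasing.
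\end{proof}

\section{More on decoupling constants}\label{secconst}

We begin with two observations about boxes. First,
\begin{equation}\label{nest}
I'\subseteq I\quad\Longrightarrow\quad U_{I'}\subseteq U_I\ \text{ and }\ (I')^A\subseteq I^A.
\end{equation}
The second inclusion is clear. For the first, let $I=[c,c+\sigma]$ and $I'=[c',c'+\sigma']$. Since $\ell_{j,c}=\sum_i\binom ji(c'-c)^{j-i}\ell_{i,c'}$, we have $|\ell_{j,c}|\le(c'-c+\sigma')^j\le\sigma^j$ on $U_{I'}$.

Second, for $a\in\R$ and $b>0$ there is an invertible affine map $T$ with $T\gamma(s)=\gamma(a+bs)$, and it satisfies $TU_I=U_{a+bI}$. An affine change of frequency corresponds to a linear change of variables and a scalar modulation. It therefore does not affect a decoupling inequality.

\begin{prop}\label{enlarge}
Let $A\geq1$ be an integer, and let $I$ range over at most $N$ consecutive intervals of equal length in $\R$. If $f=\sum_If_I$ with $f_I\in\cF(U_{I^A})$, then
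\[
\|f\|_p\le A^{1/2}D_p(N)[f]_p.
\]
\end{prop}

\begin{proof}
The case $A=1$ follows from the second observation, after adding zero terms if necessary. In general, number the intervals and sort them by their index modulo $A$. Within each class the intervals $I^A$ are consecutive and of equal length. Apply the case $A=1$ to each class and use Cauchy--Schwarz.
\end{proof}

We next fix some kernels. For $J=[c,c+\sigma]$, the affine map
\[
L_J\xi=\big(\sigma^{-j}\ell_{j,c}(\xi)\big)_{j=1}^k
\]
sends $U_J$ onto $[-1,1]^k$. Let $S_J$ be its linear part. For a scalar function $\psi$, define
\[
\psi_J(x)=|\det S_J|^{-1}\psi\big((S_J^{\mathsf T})^{-1}x\big),\qquad\text{so that}\quad\widehat{\psi_J}(\xi)=\hat\psi(S_J\xi).
\]
Fix a Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]^k$ and is supported in $[-2,2]^k$. Put
\[
P_Jg=\big(e(\gamma(c)\cdot{})\,\varphi_J\big)*g.
\]
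The multiplier of $P_J$ is $\hat\varphi\circ L_J$. Hence $P_J$ is the identity on $\cF(U_J)$ and maps integrable functions into $\cF(U_{J^2})$. Also $\|P_Jg\|_q\lesssim\|g\|_q$ for $1\le q\le\infty$, uniformly in $J$.

\begin{proof}[Proof of Proposition \ref{exponent}]
We have $1\le D_p(N)\le N^{1/2}$. By \eqref{nest} and Proposition \ref{enlarge}, $D_p$ is nondecreasing and $D_p(NN')\le D_p(N)D_p(N')$. So the limit exists and lies in $[0,\frac12]$. The boxes $U_I$, $I\in\cP_N$, have bounded overlap, and Plancherel's theorem gives $\eta(2)=0$.

By Proposition \ref{enlarge}, the operator $(g_I)\mapsto\sum_IP_Ig_I$ from $l^2(L^p)$ to $L^p$ has norm comparable to $D_p(N)$. The spaces $L^p(\R^k;S^p)$ form a complex interpolation scale \cite{PX}. Hence $\eta$ is a convex function of $1/p$, which means that $\Lambda$ is a convex function of $p$. The bounds on its slopes follow from $\Lambda(2)=0\le\Lambda(p)\le p/2$.
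\end{proof}

\section{Decoupling with a matrix weight}\label{secweight}

In this section $k\ge2$ and $t=k(k-1)$, and we assume Theorem \ref{main} in degree $k-1$. Note that $t=p_{k-1}\geq2$. Let $K\le M$ be powers of $2$, and let $\tau,\tau'\in\cP_K$ be disjoint, so that their distance is at least $1/K$. Constants may depend on $K$.

\begin{thm}\label{weighted}
Let
\[
X=\sum_{\theta\in\cP_M(\tau)}X_\theta,\qquad Y=\sum_{I\in\cP_{M^k}(\tau')}Y_I,
\]
with $X_\theta\in\cF(U_{\theta^2})$ and $Y_I\in\cF(U_{I^2})$. Then for every $\eps>0$,
\[
\big\|X|Y|^{2/t}\big\|_t\lesssim_\eps M^\eps[X]_t[Y]_\infty^{2/t}.
\]
\end{thm}

The pieces of $X$ have length $M^{-1}$, while those of $Y$ have length $M^{-k}$. This difference of scales is what raises the exponent from $k(k-1)$ to $k(k+1)$ in Section \ref{secbil}.

\subsection{A trace function}
For matrices $Z$ and $V\ge0$, define
\[
\Phi(Z,V)=\|ZV^{1/t}\|_{S^t}^t=\tr\big(ZV^{2/t}Z^*\big)^{t/2}.
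\]
This is homogeneous of degree one in $V$. It is nondecreasing in $V$, because $V\mapsto V^{2/t}$ is operator monotone. It is also concave in $V$, by the following result.

\begin{thm}[Epstein \cite{Eps}; see also {\cite[Theorem 1.1]{CL}}]\label{epstein}
For $0<\alpha\le1$ and any matrix $B$, the map $V\mapsto\tr(B^*V^\alpha B)^{1/\alpha}$ is concave on positive semidefinite matrices.
\end{thm}

For matrix-valued functions $Z$ and $V\ge0$, put
\[
Q(Z,V)=\Big(\int\Phi(Z(x),V(x))\,dx\Big)^{1/t}=\|ZV^{1/t}\|_t.
\]
With $W=Y^*Y$, the quantity to be estimated is $Q(X,W)$.

\subsection{Averaging the weight}
Fix even positive functions $\omega$ and $\psi$ of integral $1$, with Fourier transforms supported in the unit ball, such that
\[
\omega(x)\sim(1+|x|)^{-k-1},\qquad\psi(x)\sim(1+|x|)^{-2k-2}.
\]
They are obtained by convolving the right-hand sides with the square of a real even band-limited Schwartz function. For $R>0$ write $\omega_R(x)=R^{-k}\omega(x/R)$. Then
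\begin{equation}\label{omega}
\omega_R(x-y)\lesssim\Big(1+\frac{|y|}R\Big)^{k+1}\omega_R(x),\qquad\omega_R*\omega_{R'}\lesssim\omega_R\quad(R'\le R).
\end{equation}
For $r\ge1$ define
\[
V_r=W*\omega_{r^k}.
\]
Since $W\ge0$, an inequality between real convolution kernels gives the same inequality between the resulting matrices. In particular,
\begin{equation}\label{slow}
V_r(x)\lesssim\big(1+r^{-k}|x-y|\big)^{k+1}V_r(y).
\end{equation}

\begin{lem}\label{average}
Let $r$ be a power of $2$ with $K\le r\le M$. Let $I\in\cP_r(\tau)$ and $Z\in\cF(U_{I^2})$. If $V=W$, or if $V=V_{r'}$ with $1\le r'\le r$, then
\[
Q(Z,V)\lesssim Q(Z,V_r).
\]
\end{lem}

\begin{proof}Put $J=I^2$ and $R=r^k$, and let $c\in\tau$ be the left endpoint of $I$. We have $Z=P_JZ$ and $|\varphi_J|\lesssim\psi_J$. The triangle inequality in $S^t$ and Jensen's inequality give
\[
\Phi(Z(x),V(x))\lesssim\int\Phi(Z(x-y),V(x))\psi_J(y)\,dy.
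\]
Integrate in $x$, substitute $z=x-y$, and apply Theorem \ref{epstein}:
\[
Q(Z,V)^t\lesssim\iint\Phi(Z(z),V(z+y))\psi_J(y)\,dy\,dz\le Q(Z,V*\psi_J)^t.
\]
It remains to prove that $V*\psi_J\lesssim V_r$. By the second inequality in \eqref{omega}, it suffices to treat $V=W$.

Let $\zeta$ lie in the Fourier support of $W*\psi_J$. The Fourier support of $Y$ lies within $O(M^{-k})$ of $\gamma(\tau')$. Hence
\[
\zeta=\gamma(s)-\gamma(s')+O(M^{-k})\qquad\text{for some }s,s'\in\tau'.
\]
On the other hand $|S_J\zeta|\le1$, and the last coordinate of this condition gives
\[
|(s-c)^k-(s'-c)^k|\lesssim r^{-k}+M^{-k}\lesssim R^{-1}.
\]
The numbers $s-c$ and $s'-c$ have the same sign and absolute value at least $1/K$. Therefore $|s-s'|\lesssim R^{-1}$, and so $|\zeta|\lesssim R^{-1}$.

It follows that $W*\psi_J$ is unchanged by convolution with $R^{-k}\chi(\cdot/R)$, for a fixed real Schwartz function $\chi$. Since $\chi\lesssim\omega$, we get
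\[
W*\psi_J\lesssim W*\psi_J*\omega_R.
\]
Finally, $\|S_J\|\lesssim R$, so \eqref{omega} gives
\begin{align*}
\psi_J*\omega_R(x)&=\int\omega_R(x-S_J^{\mathsf T}y)\psi(y)\,dy\\
&\lesssim\omega_R(x)\int(1+|y|)^{k+1}\psi(y)\,dy\lesssim\omega_R(x).
\end{align*}
Thus $W*\psi_J\lesssim V_r$.
\end{proof}

\subsection{Decoupling in lower degree}
For a dyadic interval $I\subseteq\tau$ of length at least $1/M$, put $X_I=\sum_{\theta\subseteq I}X_\theta$. By \eqref{nest}, $X_I\in\cF(U_{I^2})$. The next lemma is the lower degree step of \cite{BDG,GLYZ}, with a matrix weight.

\begin{lem}\label{lower}
Let $K\le r\le r'\le M$ be powers of $2$ with $(r')^{k-1}\le r^k$. Then for $I\in\cP_r(\tau)$ and $\eps>0$,
\[
Q(X_I,V_r)\lesssim_\eps M^\eps\Big(\sum_{I'\in\cP_{r'}(I)}Q(X_{I'},V_r)^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Put $R=r^k$. Fix a Schwartz function $h$ with $|h|\ge1$ on the unit ball and $\hat h$ supported in the unit ball. For $y\in\R^k$ and a matrix-valued function $Z$, define
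\[
Z^y(x)=h\Big(\frac{x-y}R\Big)Z(x)V_r(y)^{1/t}.
\]
We claim that
\begin{equation}\label{local}
Q(Z,V_r)^t\sim R^{-k}\int\|Z^y\|_t^t\,dy.
\end{equation}
For the bound $\lesssim$, keep only the pairs with $|x-y|\le R$, where $V_r(x)\lesssim V_r(y)$. For the reverse bound, use \eqref{slow} with $x$ and $y$ exchanged, together with the rapid decay of $h$. In both cases we use that $\Phi$ is monotone and homogeneous in its second argument.

Fix $y$. The matrix $V_r(y)$ is constant in $x$, so $X_{I'}^y$ has Fourier support in $U_{(I')^2}+B(0,R^{-1})$. If $c'$ is the left endpoint of $I'$ and $j\le k-1$, then on this set
\[
|\ell_{j,c'}|\le(2/r')^j+O(R^{-1})\le(A/r')^j
\]
for an integer $A=A(k)$. Here we used $R\ge(r')^{k-1}$.

These functions $\ell_{j,c'}$ involve only the first $k-1$ coordinates. Hence, for each fixed $x_k$, the function $X_{I'}^y(\cdot,x_k)$ has Fourier support in the box of degree $k-1$ over $(I')^A$. Apply Theorem \ref{main} and Proposition \ref{enlarge} in degree $k-1$ at the exponent $t$. Then integrate in $x_k$, using Minkowski's inequality and $t\ge2$. We obtain
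\[
\|X_I^y\|_t\lesssim_\eps M^\eps\Big(\sum_{I'}\|X_{I'}^y\|_t^2\Big)^{1/2}.
\]
Take the $L^t$ norm in $y$, use Minkowski's inequality once more, and apply \eqref{local}.
\end{proof}

\subsection{Proof of Theorem \ref{weighted}}
Let $0<\eps<1$. We may assume that $M$ is large in terms of $\eps$, $k$ and $K$, since otherwise the triangle inequality suffices.

Let $r_0$ be the largest power of $2$ not exceeding $M^\eps$. Let $r_{i+1}$ be the largest power of $2$ not exceeding $\min(M,r_i^{k/(k-1)})$. Then $r_0\ge\max(K,M^{\eps/2})$ and $r_{i+1}\ge\min(M,r_i^{1+1/k})$. Hence $r_m=M$ for some $m=m(k,\eps)$. Put
\[
E_i=\Big(\sum_{I\in\cP_{r_i}(\tau)}Q(X_I,V_{r_i})^2\Big)^{1/2}.
\]
The triangle inequality, Cauchy--Schwarz and Lemma \ref{average} give $Q(X,W)\lesssim r_0^{1/2}E_0$. Lemma \ref{lower}, followed by Lemma \ref{average} at the scale $r_{i+1}$, gives $E_i\lesssim_\eps M^{\eps/m}E_{i+1}$. Therefore
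\[
Q(X,W)\lesssim_\eps M^{2\eps}E_m\le M^{2\eps}[X]_t\|V_M\|_\infty^{1/t}.
\]

Now expand
\[
V_M=\sum_{I,I'}(Y_I^*Y_{I'})*\omega_{M^k}.
\]
Looking at the first frequency coordinate, we see that a term vanishes unless the left endpoints of $I$ and $I'$ are within $5M^{-k}$ of each other. Each remaining term has norm at most $\|Y_I\|_\infty\|Y_{I'}\|_\infty$. Hence $\|V_M\|_\infty\lesssim[Y]_\infty^2$, which proves the theorem. \qed

\section{A splitting lemma}\label{secsplit}

Theorem \ref{weighted} involves $L^t$ and $L^\infty$ norms, whereas Theorem \ref{bilinear} provides only $L^p$ norms. We pass between them by splitting according to amplitude, a device that goes back in this subject to Wolff \cite{Wol}.

\begin{lem}\label{split}
Let $2<p<\infty$, and let $g=\sum_Ig_I$ be a finite sum with $g_I\in\cF(U_I)$. For every $\lambda>0$ there are decompositions $g_I=g_I^\flat+g_I^\sharp$, with $g_I^\flat,g_I^\sharp\in\cF(U_{I^2})$, such that
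\begin{equation}\label{splitinf}
[g^\flat]_\infty\lesssim\lambda.
\end{equation}
Moreover, if $\lambda$ ranges over $a2^{\Z}$ for any $a>0$, then
\begin{align}
\sum_\lambda\lambda^{p-q}[g^\flat]_q^q&\lesssim[g]_p^p\qquad(p<q<\infty),\label{splitlow}\\
\sum_\lambda\lambda^{p-q}[g^\sharp]_q^q&\lesssim[g]_p^p\qquad(2\le q<p).\label{splithigh}
\end{align}
\end{lem}

\begin{proof}
Discard the terms that vanish identically. Put $w_I=\|g_I\|_p/[g]_p$, so that $\sum_Iw_I^2=1$. Using the functional calculus at each point, define
\[
g_I^\flat=P_I\big(g_I1_{[0,\lambda w_I]}(|g_I|)\big),\qquad
g_I^\sharp=P_I\big(g_I1_{(\lambda w_I,\infty)}(|g_I|)\big).
\]
Their sum is $P_Ig_I=g_I$. Also $\|g_I^\flat\|_\infty\lesssim\lambda w_I$, which gives \eqref{splitinf}.

Let $s_i(x)$ be the singular values of $g_I(x)$. For $q>p$,
\begin{align*}
\sum_\lambda\lambda^{p-q}\|g_I^\flat\|_q^q
&\lesssim\int\sum_{i:\,s_i(x)>0}s_i(x)^q\sum_{\lambda\ge s_i(x)/w_I}\lambda^{p-q}\,dx\\
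&\lesssim w_I^{q-p}\|g_I\|_p^p=w_I^q[g]_p^p.
\end{align*}
Minkowski's inequality in $l^{q/2}$ gives \eqref{splitlow}. For $q<p$, the same computation with the sum over $\lambda<s_i(x)/w_I$ gives \eqref{splithigh}.
\end{proof}

We also need the distribution function
\[
\mu(g;\lambda)=\int\#\{\text{singular values of }g(x)\text{ greater than }\lambda\}\,dx.
\]
A matrix has at most $m$ singular values greater than $\lambda$ exactly when it is within $\lambda$, in operator norm, of a matrix of rank at most $m$. It follows that
\begin{equation}\label{fan}
\begin{aligned}
\mu(g+g';\lambda+\lambda')&\le\mu(g;\lambda)+\mu(g';\lambda'),\\
\mu(gg';\lambda\lambda')&\le\mu(g;\lambda)+\mu(g';\lambda').
\end{aligned}
\end{equation}
Also $\mu(g^*;\lambda)=\mu(g;\lambda)\le\lambda^{-q}\|g\|_q^q$, and $\|g\|_q^q$ is comparable to $\sum_\lambda\lambda^q\mu(g;\lambda)$ when $\lambda$ ranges over a geometric progression of fixed ratio.

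\section{Proof of the bilinear inequality}\label{secbil}

We now prove Theorem \ref{bilinear}. At a given height $H$, we discard the small part of one factor at scale $M^{-1}$ and the large part of the other at scale $M^{-k}$. Decoupling at exponents just above and just below $p$ shows that the discarded parts are negligible. Theorem \ref{weighted} controls what is left.

\subsection{Parameters}
Write $\Lambda=\Lambda(p)$, $u=\Lambda'(p)$ and $t=k(k-1)$. Put
\[
\Delta=\Lambda-(p-p_k)u>0,\qquad b=\frac\Delta{2p}.
\]
By differentiability, there is $\nu\in(0,1)$ such that $q_\pm=p\pm\nu$ satisfy
\begin{equation}\label{diff}
\Lambda(q_\pm)\le\Lambda\pm u\nu+\frac{b\nu}{2k}.
\end{equation}
Finally put $\beta=b\nu/(4(p+1))$. None of these numbers depends on $K$. Below, $\eps>0$ is arbitrary, and constants may depend on $\eps$, $K$ and these parameters.

Normalise $[f]_p=1$. We decompose $F=f_\tau$ at the coarse scale and $G=f_{\tau'}$ at the fine scale:
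\[
F=\sum_{\theta\in\cP_M(\tau)}f_\theta,\qquad G=\sum_{I\in\cP_{M^k}(\tau')}f_I.
\]
By Proposition \ref{enlarge} and the definition of $\Lambda$,
\begin{equation}\label{basic}
[F]_p^p\lesssim M^{(k-1)\Lambda+\eps},\qquad[G]_p\le1,\qquad\|F\|_p^p+\|G\|_p^p\lesssim M^{k\Lambda+\eps}.
\end{equation}
For each $H\in2^{\Z}$, apply Lemma \ref{split} to $F$ and to $G$, with the respective thresholds
\[
\lambda_1=HM^{-u-b},\qquad\lambda_2=HM^{-ku+b}.
\]
This gives decompositions $F=F^\flat+F^\sharp$ and $G=G^\flat+G^\sharp$, which depend on $H$.

\subsection{The negligible terms}
Define
\[
\mathcal E(H)=\mu(F;HM^\beta)+\mu(G;HM^\beta)+\mu(F^\flat;HM^{-\beta})+\mu(G^\sharp;HM^{-\beta}).
\]
We claim that
\begin{equation}\label{error}
\sum_HH^p\mathcal E(H)\lesssim M^{k\Lambda-\beta p+2\eps}.
\end{equation}
For the first two terms this follows from \eqref{basic}.

For the third term, use Chebyshev's inequality and Proposition \ref{enlarge} at the exponent $q_+$, followed by \eqref{splitlow}, \eqref{basic} and \eqref{diff}:
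\begin{align*}
\sum_HH^p\mu(F^\flat;HM^{-\beta})
&\lesssim M^{\beta q_++\Lambda(q_+)+\eps}\sum_HH^{-\nu}[F^\flat]_{q_+}^{q_+}\\
&\lesssim M^{\beta q_++\Lambda(q_+)-(u+b)\nu+\eps}[F]_p^p\\
&\lesssim M^{k\Lambda+\beta q_+-b\nu/2+2\eps}.
\end{align*}
The fourth term has at most $M^k$ pieces. Using the exponent $q_-$ and \eqref{splithigh}, we get
\begin{align*}
\sum_HH^p\mu(G^\sharp;HM^{-\beta})
&\lesssim M^{\beta q_-+k\Lambda(q_-)+\eps}\sum_HH^{\nu}[G^\sharp]_{q_-}^{q_-}\\
&\lesssim M^{\beta q_-+k\Lambda(q_-)+(ku-b)\nu+\eps}\\
&\le M^{k\Lambda+\beta q_--b\nu/2+\eps}.
\end{align*}
Since $\beta q_\pm\le b\nu/4$ and $\beta p\le b\nu/4$, the claim follows.

\subsection{The main term}
By \eqref{fan}, both $\mu(F^\sharp;2HM^\beta)$ and $\mu(G^\flat;2HM^\beta)$ are at most $\mathcal E(H)$. Write
\[
FG^*=F^\flat G^*+F^\sharp(G^\sharp)^*+F^\sharp(G^\flat)^*.
\]
Again by \eqref{fan},
\[
\mu(F^\flat G^*;H^2)\le\mathcal E(H),\qquad\mu(F^\sharp(G^\sharp)^*;2H^2)\le2\mathcal E(H).
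\]
For the last product, use a polar decomposition $G^\flat=v|G^\flat|$ with $v$ unitary. It gives
\[
F^\sharp(G^\flat)^*=\big(F^\sharp|G^\flat|^{2/t}\big)\big(|G^\flat|^{1-2/t}v^*\big).
\]
The distribution function of the second factor at the level $(2HM^\beta)^{1-2/t}$ is at most $\mathcal E(H)$. (When $t=2$, that factor is unitary and the distribution function at this level is zero.) Since
\[
H^{1+2/t}M^{-\beta}\cdot(2HM^\beta)^{1-2/t}\le2H^2,
\]
we may apply Chebyshev's inequality to the first factor at the level $H^{1+2/t}M^{-\beta}$. Altogether,
\begin{equation}\label{total}
\mu(FG^*;5H^2)\le4\mathcal E(H)+M^{\beta t}H^{-t-2}\big\|F^\sharp|G^\flat|^{2/t}\big\|_t^t.
\end{equation}

Theorem \ref{weighted} and \eqref{splitinf} give
\[
\big\|F^\sharp|G^\flat|^{2/t}\big\|_t^t\lesssim M^\eps[F^\sharp]_t^t\,H^2M^{-2ku+2b}.
\]
By \eqref{splithigh} with $q=t$, and by \eqref{basic},
\[
\sum_HH^{p-t}[F^\sharp]_t^t\lesssim M^{(u+b)(p-t)+(k-1)\Lambda+\eps}.
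\]
Multiply the last term of \eqref{total} by $H^p$ and sum over $H$. The result is $O(M^{\alpha+2\eps})$, where
\[
\alpha=(k-1)\Lambda+u(p-t-2k)+b(p-t+2)+\beta t.
\]
Now $t+2k=p_k$. Moreover $b(p-t+2)\le\Delta/2$ and $\beta t\le\beta p\le\Delta/4$. Hence
\[
\alpha\le k\Lambda-\Delta/4\le k\Lambda-\beta p.
\]

Combining this with \eqref{error} and \eqref{total}, we obtain
\[
\|FG^*\|_{p/2}^{p/2}\lesssim\sum_HH^p\mu(FG^*;5H^2)\lesssim M^{k\Lambda-\beta p+2\eps}.
\]
Take $\eps=\beta p/4$, and recall that $N=M^k$ and $\Lambda=p\,\eta(p)$. This gives Theorem \ref{bilinear} with $\kappa=\beta/k$, and completes the proof of Theorem \ref{main}. \qed

\section{Polynomial curves}\label{secpoly}

In this section $2\le p\le p_k$.

\subsection{Curves with nonvanishing torsion}
We use the iteration of Pramanik and Seeger \cite{PS}.

\begin{prop}\label{nondeg}
Let $\Gamma:[0,1]\to\R^k$ be a $C^{k+1}$ curve with
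\[
|\Gamma^{(j)}|\le B\quad(1\le j\le k+1),\qquad|\det(\Gamma',\dots,\Gamma^{(k)})|\ge B^{-1}.
\]
Let $I$ range over subintervals of $[0,1]$ with disjoint interiors and lengths in $[\sigma,2\sigma]$. If $f=\sum_If_I$ with $f_I\in\cF(\conv\Gamma(I))$, then
\[
\|f\|_p\lesssim_{B,\eps}\sigma^{-\eps}[f]_p.
\]
\end{prop}

\begin{proof}
We may assume that $\eps<1$ and that $\sigma$ is small. Let $J=[c,c+\rho]$ be a dyadic interval with $\rho\ge\sigma$. Let $g_J$ be the sum of those $f_I$ for which the left endpoint of $I$ lies in $[c,c+\rho)$. Its Fourier support lies in the convex hull of $\Gamma(J^3\cap[0,1])$.

By Taylor's theorem, there is an invertible affine map $T$ such that
\[
T\Gamma(c+\rho v)=\gamma(v)+O_B(\rho)\qquad(0\le v\le3,\ c+\rho v\le1).
\]
Let $J'\subseteq J$ be dyadic, of length $\rho'\ge\max(\sigma,\rho^{1+1/k})$. Put $\tilde J=(J'-c)/\rho$, an interval of length $\rho'/\rho$. Since $\rho\le(\rho'/\rho)^k$, the map $T$ sends $\Gamma((J')^3\cap[0,1])$ into $U_{\tilde J^A}$ for an integer $A=A(k,B)$. As this box is convex, Theorem \ref{main} and Proposition \ref{enlarge} give, for every $\eps'>0$,
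\[
\|g_J\|_p\lesssim_{B,\eps'}\sigma^{-\eps'}\Big(\sum_{J'\subseteq J,\ |J'|=\rho'}\|g_{J'}\|_p^2\Big)^{1/2}.
\]

Pass to a dyadic length comparable to $\sigma^\eps$ by Cauchy--Schwarz. After $m=O_{k,\eps}(1)$ applications of the last inequality, with $\eps'=\eps/m$, we reach the dyadic length in $[\sigma,2\sigma)$. At that length each $g_J$ is a sum of at most two of the $f_I$. The total loss is $O_{B,\eps}(\sigma^{-2\eps})$.
\end{proof}

\subsection{Proof of Theorem \ref{poly}}
The components of $\Gamma'$ are linearly independent polynomials. Hence their Wronskian $\mathcal W=\det(\Gamma',\dots,\Gamma^{(k)})$ is a nonzero polynomial, of degree at most $kd$. Let $\mathcal Z$ consist of $0$, $1$, and those real parts of roots of $\mathcal W$ that lie in $[0,1]$. Mark the points
\[
z\quad\text{and}\quad z\pm2^{-m},\qquad z\in\mathcal Z,\quad0\le m\le\lceil\log_2(1/\delta)\rceil.
\]
Only $O_d(\log(2/\delta))$ intervals of $\cP$ contain a marked point, and Cauchy--Schwarz disposes of them.

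Every other interval of $\cP$ lies in one of $O_d(\log(2/\delta))$ gaps $J$ between consecutive marked points, and such a gap has length greater than $\delta$. On $J$, the distance to each $z\in\mathcal Z$ varies by a factor of at most $2$. The same is then true of the distance to each complex root of $\mathcal W$. Therefore
\begin{equation}\label{wronsk}
\sup_J|\mathcal W|\le2^{kd}\inf_J|\mathcal W|.
\end{equation}

Rescale $J$ to $[0,1]$. Apply an invertible affine map of $\R^k$ so that the components of the rescaled curve have no constant term and have orthonormal coefficient vectors in $\R^d$. Curves normalised in this way form a compact family, and none of them has identically zero Wronskian. So the maximum of the absolute value of the Wronskian on $[0,1]$ is bounded below in terms of $k$ and $d$. By \eqref{wronsk}, so is its minimum. Thus Proposition \ref{nondeg} applies with $B=B(k,d)$.

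The rescaled intervals still have length at least $\delta$. As in \cite[Section 4]{Yang}, sort them into $O(\log(2/\delta))$ classes, in each of which the lengths agree up to a factor of $2$. Apply Proposition \ref{nondeg} to each class in each gap, and sum by Cauchy--Schwarz. The logarithmic factors are absorbed into $\delta^{-\eps}$. \qed

\section{Appendix}

Theorem \ref{main} has the following consequence, whose statement involves no Fourier transform.

\begin{cor}
Let $2\le p\le k(k+1)$, and let $a_1,\dots,a_n$ and $b_1,\dots,b_n$ be arbitrary points of $\R^k$. For $I\in\cP_N$, let $T_I$ be an $n\times n$ matrix whose $(i,j)$ entry vanishes unless $a_i-b_j\in U_I$. Then
\[
\Big\|\sum_IT_I\Big\|_{S^p}\lesssim_\eps N^\eps\Big(\sum_I\|T_I\|_{S^p}^2\Big)^{1/2},
\]
with a constant independent of $n$ and of the points.
\end{cor}

\begin{proof}
Let $h\ne0$ be a Schwartz function whose Fourier transform is supported so close to the origin that $U_I+\operatorname{supp}\hat h\subseteq U_{I^2}$ for every $I\in\cP_N$. Put
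\[
f_I(x)=h(x)\operatorname{diag}\big(e(a_i\cdot x)\big)\,T_I\operatorname{diag}\big(e(-b_j\cdot x)\big).
\]
Then $f_I\in\cF(U_{I^2})$. The diagonal matrices are unitary and do not depend on $I$. Hence
\[
\|f_I\|_p=\|h\|_{L^p}\|T_I\|_{S^p},\qquad\Big\|\sum_If_I\Big\|_p=\|h\|_{L^p}\Big\|\sum_IT_I\Big\|_{S^p}.
\]
Apply Proposition \ref{enlarge} and Theorem \ref{main}, and divide by $\|h\|_{L^p}$.
\end{proof}

\end{document}
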